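\documentclass{amsart}
\usepackage{amssymb,amsfonts}

\theoremstyle{plain}
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{corollary}[subsection]{Corollary}
\newtheorem{lemma}[subsection]{Lemma}
\numberwithin{equation}{section}

\newcommand{\ent}{\mathbf{H}}
\newcommand{\I}{\mathbf{I}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\hh}{\mathfrak{h}}
\newcommand{\bb}{\mathfrak{b}}
\newcommand{\cc}{\mathfrak{c}}
\newcommand{\ii}{\mathfrak{i}}

\begin{document}

\title{A polynomial Freiman theorem in nilpotent groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a $K$-approximate subgroup of an $s$-step nilpotent group is covered by $K^{O_s(1)}$ cosets of a subgroup of Hirsch length $O(\log K)$, where the last constant is absolute. This extends the weak polynomial Freiman--Ruzsa theorem from lattices to nilpotent groups. The same conclusion follows for linear groups in characteristic zero.
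\end{abstract}

\maketitle

\section{Introduction}

Suppose that a finite set $A$ in a lattice satisfies
$$|A+A|\leq K|A|.$$
Freiman's theorem says that $A$ is essentially of low dimension. The sharp form of this assertion, known as the weak polynomial Freiman--Ruzsa conjecture, is now a theorem of Gowers, Green, Manners and Tao \cite{GGMT,GMT}: the set $A$ is covered by $K^{O(1)}$ cosets of a subgroup of rank $O(\log K)$.

Fisher, Katz and Peng \cite{FKP}, following work of Tao \cite{Tao} on the Heisenberg group, showed that the logarithm of an approximate group in a nilpotent Lie group is nearly closed under sums and brackets. One would like to know that it is close to an actual Lie algebra, of the dimension that the abelian theory predicts, and with only polynomial loss. We show that this is so.

Throughout, $K\geq 2$. A \emph{$K$-approximate group} is a finite subset $A$ of a group such that $1\in A=A^{-1}$ and $AA$ is covered by $K$ left translates of $A$. We write $C$ for absolute constants and $C_s$ for constants depending only on $s$. Their values may change from line to line.

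\begin{theorem}\label{main}
Let $A$ be a $K$-approximate group in a simply connected $s$-step nilpotent Lie group $N$. Then the Lie algebra $\mathfrak n$ of $N$, regarded as a Lie algebra over $\Q$, has a subalgebra $\hh$ with
$$\dim_{\Q}\hh\leq C\log K$$
and with the following properties.
\begin{enumerate}
\item The set $\log A$ is covered by $K^{C_s}$ cosets of $\hh$.
\item The set $A$ is covered by $K^{C_s}$ left cosets of the group $\exp\hh$.
\end{enumerate}
\end{theorem}

Informally, a polynomial proportion of $A$ has only $O(\log K)$ degrees of freedom, counting all of its iterated commutators. Since the dimension is taken over $\Q$, the theorem also applies to abstract groups.

\begin{corollary}\label{cor}
Let $A$ be a $K$-approximate group in a group $G$.
\begin{enumerate}
\item If $G$ is $s$-step nilpotent, then $A$ is covered by $K^{C_s}$ left cosets of a finitely generated subgroup of Hirsch length at most $C\log K$.
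\item If $G=\mathrm{GL}_d(k)$ with $k$ a field of characteristic zero, then $A$ is covered by $K^{C_d}$ left cosets of a finitely generated nilpotent subgroup of Hirsch length at most $C\log K$.
\end{enumerate}
\end{corollary}

Both bounds are best possible apart from the constants. The box $\{-M,\dots,M\}^r$ is a $2^r$-approximate group which meets at least $2M+1$ cosets of each subgroup of $\Z^r$ of rank less than $r$. The set $\{0,\pm e_1,\dots,\pm e_r\}$ is a $(2r+1)$-approximate group which meets at least $r-h$ cosets of each subgroup of rank $h$.

The closest earlier results are as follows. The structure theorem of Breuillard, Green and Tao \cite{BGTstructure} gives dimension $O(\log K)$ with no effective bound on the number of cosets. Their nilpotent dimension lemma \cite{BGTdim} gives dimension $K^{O(1)}$ with $\exp(K^{O(1)})$ cosets, uniformly in the step. Tointon \cite{Tointon}, improving on Breuillard and Green \cite{BG}, covers $A$ by $\exp((\log K)^{O_s(1)})$ translates of a nilprogression of rank $(\log K)^{O_s(1)}$.

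Combining \cite{FKP} with \cite{GGMT} puts a polynomial proportion of $\log A$ in a coset of a \emph{subspace} of dimension $O_s(\log K)$. However, that subspace may generate a Lie algebra of dimension about $(\log K)^s$. We therefore have to shrink it, at polynomial cost, until it is almost closed under brackets.

Our main tool for this is Lemma \ref{bilinear}. It is an analogue, for sets of small doubling in rational vector spaces, of the theorem that slice rank is linear in analytic rank over finite fields \cite{AKZ,CM}. We borrow the plan of Lampert's proof of that theorem \cite{Lampert}: pass to a random kernel, a step he credits to an observation of Moshkovitz and Zhu, and then halve the rank as in \cite{HS}, in the spirit of \cite{Flanders}. In our setting there is no uniform measure on a subspace. In its place we use a minimizer of an entropy functional, a device taken from \cite{GGMT,GGMTodd}. The Jacobi identity then controls all longer brackets, and a separate descent along the lower central series removes the step from the dimension bound.

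Two things are not proved here. The exponent $C_s$ is effective but very large, and we do not know whether it can be taken independent of $s$. We also do not produce a progression of size $K^{O_s(1)}|A|$. Already for $s=1$ that would be the strong polynomial Freiman--Ruzsa conjecture over $\Z$.

\section{Proofs}

All vector spaces and Lie algebras are over $\Q$. Random variables take finitely many values, and $\ent$ and $\I$ denote entropy and mutual information. We often use the fact that a sum of independent random variables has at least the entropy of each summand. For independent $P,Q$ we write
$$d[P;Q]=\ent(P-Q)-\tfrac12\ent(P)-\tfrac12\ent(Q)\geq\tfrac12|\ent(P)-\ent(Q)|.$$

For a finite set $X$ and a subspace $V$, let $\iota(X,V)$ be the logarithm of the number of cosets of $V$ which meet $X$. Then $\iota(X,V\cap V')\leq\iota(X,V)+\iota(X,V')$. If some coset of $V$ contains $r$ points of $X$, then translates of these points by elements from distinct cosets are disjoint. So for any finite nonempty set $E$,
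\begin{equation}\label{cover}
\iota(E,V)\leq\log\frac{|X+E|}{r}.
\end{equation}

We begin with the abelian input.

\begin{lemma}\label{wpfr}
\begin{enumerate}
\item If $X$ is a finite nonempty subset of a vector space and $|X+X|\leq K|X|$, then there is a subspace $V$ with $\dim V\leq C\log K$ and $\iota(X,V)\leq C\log K$.
\item If $P,Q$ are independent random variables in a vector space and $d=d[P;Q]$, then there is a subspace $W$ with $\dim W\leq Cd$ and $\ent(Q\bmod W)\leq Cd$.
\end{enumerate}
\end{lemma}

\begin{proof}
By \cite[Theorem 1.3]{GGMT}, a subset of $X$ of size at least $K^{-C}|X|$ has affine dimension at most $C\log K$. Now (1) follows from \eqref{cover}.

For (2) we use three facts from \cite[Propositions 1.2--1.4]{GMT}, in which $U_S$ denotes a uniform variable on $S$.
\begin{itemize}
\item There is a finite set $S$ with $d[U_S;Q]\leq C(d+1)$ and $|S-S|\leq e^{C(d+1)}|S|$.
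\item If $d$ is at most an absolute constant $\epsilon_0>0$, then $d[U_G;Q]\leq Cd$ for some finite subgroup $G$.
\item Applying a homomorphism to both arguments does not increase $d[\,\cdot\,;\cdot\,]$.
\end{itemize}
If $d\leq\epsilon_0$, then $G$ is trivial and we take $W=0$. Otherwise Pl\"unnecke's inequality and (1) give $W$ with $\dim W\leq Cd$ and $\iota(S,W)\leq Cd$. Then $\ent(Q\bmod W)\leq\iota(S,W)+2d[U_S;Q]\leq Cd$.
\end{proof}

Let $\beta:V\times V\to Y$ be an alternating bilinear map. Given subspaces $U\subset V$ and $W\subset Y$ and a vector $p\in V$, to \emph{cut} the pair $(U,W)$ by $p$ is to replace it by
$$U_p=\{v\in U:\beta(v,p)\in W\},\qquad W_p=W+\beta(U,p).$$
We write $(U_\pi,W_\pi)$ for the result of cutting successively by the terms of a finite sequence $\pi$. A pair is \emph{admissible} if it arises in this way from $(V,0)$.

\begin{lemma}\label{bilinear}
Let $B\subset V$ be finite and nonempty. Suppose that $|B+B|\leq e^L|B|$, and that $|\beta(B,y)|\leq e^L$ for every $y\in B-B$. Then there are an admissible pair $(U,W)$ and a subspace $Z\subset U$ such that
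$$\beta(Z,Z)\subset W\qquad\text{and}\qquad\iota(B,Z)\leq CL.$$
\end{lemma}

\begin{proof}
Fix $n=128$, $\eta=n^{-6}$ and $\theta=1/n+\eta$. A \emph{configuration} consists of an admissible pair $(U,W)$ and independent $B$-valued random variables $x_1,\dots,x_n$, each confined to a single coset of $U$. Given a configuration, put $S=x_1+\dots+x_n$ and
$$\rho(y)=\ent(\beta(x_1,y)\bmod W),\qquad\omega=\E\,\rho(x_2-x_2'),\qquad\Psi=\ent(S)-\theta\sum_j\ent(x_j),$$
where $x_2'$ is an independent copy of $x_2$. The function $\rho$ on $V$ is even and subadditive, and $\rho(0)=0$.

Fix a configuration which minimizes $\Psi+\omega/n$. One exists by compactness, since $(U,W)$ enters only through the partitions it induces on the finite sets $B$ and $\beta(B,B-B)$. We will show that $\omega=0$.

\smallskip
\emph{Step 1: consequences of minimality.} Let $\Sigma$ be any random variable given which $x_1,\dots,x_n$ are still independent. We claim that
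\begin{equation}\label{stable}
\I(S;\Sigma)\leq\theta\sum_j\I(x_j;\Sigma)+\frac{\omega}{n}.
\end{equation}
Indeed, conditioning on a value of $\Sigma$ gives a new configuration with the same pair $(U,W)$. The average of its $\Psi$ is $\Psi-\I(S;\Sigma)+\theta\sum_j\I(x_j;\Sigma)$. Let $a$ be a copy of $x_2$ independent of everything else, and write a difference $b-b'$ as $(b-a)-(b'-a)$. By subadditivity, the average of the new $\omega$ is at most
$$2\,\ent\big(\beta(x_1,x_2-a)\bmod W\mid\Sigma,x_2,a\big)\leq2\omega.$$
Minimality now gives \eqref{stable}.

Next let $R$ be a random variable such that, for some $k$, the pair $(x_k,R)$ is independent of the other $x_j$ jointly. Let $M_R$ be a linear map on $V$ depending on $R$, and suppose that $M_Rx_k$ is determined by $R$. We claim that
\begin{equation}\label{flat}
\ent(M_Rx_j\mid R)\leq3\,\I(x_k;R)+2\omega\qquad(j\neq k).
\end{equation}
Let $h$ be the largest of the left-hand sides, and take $\Sigma=(R,(M_Rx_j)_{j\neq k})$. Then $\I(S;\Sigma)\geq\ent(M_RS\mid R)\geq h$. Also $\I(x_k;\Sigma)=\I(x_k;R)$, and $\I(x_j;\Sigma)\leq h$ for $j\neq k$. So \eqref{stable} gives
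$$(1-(n-1)\theta)h\leq\theta\,\I(x_k;R)+\omega/n.$$
Since $1-(n-1)\theta\geq1/(2n)$ and $n\theta\leq3/2$, this proves \eqref{flat}. In particular, for a fixed linear map $M$ we may take $k=1$ and $R=Mx_1$, and obtain
\begin{equation}\label{compare}
\ent(Mx_j)\leq3\,\ent(Mx_1)+2\omega\qquad(1\leq j\leq n).
\end{equation}

\smallskip
\emph{Step 2: a random kernel.} Let $u,u'$ be copies of $x_2$, independent of each other and of $x_1,\dots,x_n$. Put $p_0=u-u'$ and $M=\beta(\cdot,p_0)\bmod W$, and let
$$\Sigma=(u,u',Mx_1,\dots,Mx_n).$$
By definition $\ent(Mx_1\mid u,u')=\omega$. Hence \eqref{compare} and \eqref{stable} give
$$\I(x_j;\Sigma)=\ent(Mx_j\mid u,u')\leq5\omega,\qquad\I(S;\Sigma)\leq5n\theta\omega+\omega/n\leq8\omega.$$

Let $(\tilde x_1,\dots,\tilde x_n)$ be a conditionally independent copy of $(x_1,\dots,x_n)$ given $\Sigma$, with sum $\tilde S$, and put $y_j=x_j-\tilde x_j$. Given $p_0$, the $y_j$ are independent and satisfy $\beta(y_j,p_0)\in W$. Let $\nu_j$ be the law of $y_j$ given $p_0$. It is the law of the difference of two copies of $x_j$ which lie in the same coset of $U_{p_0}$ and are conditionally independent given that coset. We claim that
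\begin{equation}\label{sums}
\E\,\rho(y_j)\leq17\omega,\qquad\E\,\rho(y_1+\dots+y_n)\leq26\omega.
\end{equation}
The point is that the second bound does not grow with $n$.

Let $y=y_1+\dots+y_n=S-\tilde S$. As $S$ is independent of $(u,u')$,
$$\I(y;u,u')\leq\I(S,\tilde S;u,u')=\I(\tilde S;u,u'\mid S)\leq\I(\tilde S;\Sigma,S)=\I(\tilde S;\Sigma)\leq8\omega.$$
Take a copy of the triple $(u,u',y)$ in which $u$ plays the part of $x_2$, independent of the other $x_j$. Put $R=(u',y)$ and $M_R=\beta(\cdot,y)\bmod W$. Since $\beta$ is alternating, $\beta(u-u',y)\in W$, so $M_Ru=M_Ru'$ is determined by $R$. Moreover $\I(u;R)=\I(u;y\mid u')\leq8\omega$. Thus \eqref{flat}, with $k=2$ and $j=1$, gives $\E\,\rho(y)\leq26\omega$. The same argument with $x_j$ in place of $S$, and $5\omega$ in place of $8\omega$, gives the first bound in \eqref{sums}.

\smallskip
\emph{Step 3: halving.} For a finite sequence $\pi$ of vectors of $V$, put
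$$\rho_\pi(y)=\ent\big(\beta(x_1,y)\bmod W_\pi\mid x_1\bmod U_\pi\big).$$
This function is even and subadditive. It equals $\rho$ when $\pi$ is empty, and it can only decrease when $\pi$ is extended. Write $\pi p$ for $\pi$ followed by $p$. We claim that for all $p,y\in V$,
\begin{gather}
\ent(x_1\bmod U_{\pi p})=\ent(x_1\bmod U_\pi)+\rho_\pi(p),\label{cost}\\
2\rho_{\pi p}(y)\leq\rho_\pi(y)+\rho_\pi(p+y)-\rho_\pi(p).\label{half}
\end{gather}
To see this, condition throughout on $x_1\bmod U_\pi$, and put
$$\xi=\beta(x_1,p)\bmod W_\pi,\qquad\zeta=\beta(x_1,y)\bmod W_\pi,\qquad\bar\zeta=\beta(x_1,y)\bmod W_{\pi p}.$$
Knowing $\xi$ is the same as knowing $x_1\bmod U_{\pi p}$. This gives \eqref{cost}, and shows that $\rho_{\pi p}(y)=\ent(\bar\zeta\mid\xi)$, which is at most both $\ent(\bar\zeta)$ and $\ent(\zeta\mid\xi)$. Since $\xi$ is constant modulo $W_{\pi p}$, the variable $\bar\zeta$ is a function of $\xi+\zeta$, as well as of $\zeta$. Therefore
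$$\ent(\xi+\zeta)\geq\ent(\bar\zeta)+\ent(\xi+\zeta\mid\zeta)=\ent(\bar\zeta)+\ent(\zeta\mid\xi)+\ent(\xi)-\ent(\zeta),$$
and \eqref{half} follows.

We now build a random sequence $\pi=(p_0,p_1,\dots,p_T)$ with $T=n^2$, independent of $x_1,\dots,x_n$. From here on, each $y_j$ denotes a fresh independent sample from $\nu_j$. For $t\geq1$, choose $j$ uniformly from $\{1,\dots,n\}$ and let $p_t=y_1+\dots+y_{j-1}$. Let $\pi_t=(p_0,\dots,p_t)$ and
$$r_t=\sum_j\E\,\rho_{\pi_t}(y_j).$$
By \eqref{sums}, $r_0\leq17n\omega$.

When the index $j$ is chosen to extend $\pi_t$, no term of $r_t$ increases. By \eqref{half}, the $j$th term decreases by at least
$$\tfrac12\,\E\big(\rho_{\pi_t}(y_j)-\rho_{\pi_t}(y_1+\dots+y_j)+\rho_{\pi_t}(y_1+\dots+y_{j-1})\big).$$
On averaging over $j$ the last two terms telescope, and \eqref{sums} gives
$$r_{t+1}\leq r_t-\frac{1}{2n}(r_t-26\omega).$$
Hence $r_T\leq17ne^{-n/2}\omega+26\omega\leq27\omega$. So we may fix an index $i\neq1$ with
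\begin{equation}\label{small}
\E\,\rho_\pi(y_i)\leq\frac{27\omega}{n-1}.
\end{equation}
Also, by \eqref{cost}, \eqref{sums} and subadditivity,
\begin{equation}\label{totalcost}
\E\,\ent(x_1\bmod U_\pi)\leq\sum_{t=0}^T\E\,\rho(p_t)\leq\omega+17nT\omega\leq18n^3\omega.
\end{equation}

\smallskip
\emph{Step 4: $\omega=0$.} Form a random configuration as follows. Take the pair $(U_\pi,W_\pi)$, condition each $x_j$ on its coset of $U_\pi$, and interchange the indices $2$ and $i$. Let $\Psi'$ and $\omega'$ be the new values of $\Psi$ and $\omega$.

For fixed $\pi$ let $h=\max_j\ent(x_j\bmod U_\pi)$. The conditioning lowers $\ent(S)$ on average by at least $\ent(S\bmod U_\pi)\geq h$. It lowers $\theta\sum_j\ent(x_j)$ on average by at most $n\theta h=(1+n\eta)h$. By \eqref{compare} and \eqref{totalcost}, $\E h\leq56n^3\omega$. Thus
$$\E\,\Psi'\leq\Psi+56n^4\eta\,\omega=\Psi+\frac{56}{128}\cdot\frac{\omega}{n}.$$

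Next, $\E\,\omega'=\E\,\rho_\pi(z-z')$, where $z,z'$ are copies of $x_i$ which lie in the same coset of $U_\pi$ and are conditionally independent given it. They also lie in the same coset of $U_{p_0}$. Draw a third point $z''$ independently from the law of $x_i$ conditioned on that larger coset. Given $\pi$, both $z-z''$ and $z'-z''$ have law $\nu_i$. So subadditivity and \eqref{small} give $\E\,\omega'\leq54\omega/127$.

Since $56/128+54/127<1$, the average of $\Psi'+\omega'/n$ is less than $\Psi+\omega/n$ unless $\omega=0$. By minimality, $\omega=0$.

\smallskip
\emph{Step 5: conclusion.} Let $Z_j\subset U$ be the span of the differences of the values taken by $x_j$, and let $Z=Z_1\cap Z_2$. As $\omega=0$, we have $\beta(Z_1,Z_2)\subset W$, and so $\beta(Z,Z)\subset W$.

Compare our configuration with the one having pair $(V,0)$ and all variables uniform on $B$. Pl\"unnecke's inequality gives $|nB|\leq e^{nL}|B|$, and $\ent(S)\geq\frac1n\sum_j\ent(x_j)$. Hence
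$$-\eta\sum_j\ent(x_j)\leq\Psi\leq(n+1)L-n\eta\log|B|.$$
Each $\ent(x_j)$ is at most $\log|B|$, so each is at least $\log|B|-CL$. Thus some coset of $Z_j$ contains at least $e^{-CL}|B|$ points of $B$. By \eqref{cover}, $\iota(B,Z_j)\leq CL$, and therefore $\iota(B,Z)\leq CL$.
\end{proof}

For a finite-dimensional subspace $V$ of a Lie algebra, let $F_k(V)$ be the span of all brackets of at most $k$ elements of $V$. Thus $F_0(V)=0$ and $F_1(V)=V$. Put
$$\epsilon_k(V)=\dim F_k(V)-\dim V.$$
The next lemma explains why we kept track of how $W$ was built.

\begin{lemma}\label{jacobi}
Define $\beta:V\times V\to F_2(V)/V$ by $\beta(x,y)=[x,y]+V$. Let $(U,W)$ be admissible for $\beta$, and let $Z\subset U$ be a subspace with $\beta(Z,Z)\subset W$. Then for every $k\geq1$,
$$\epsilon_{k+1}(Z)\leq2\epsilon_k(V)+2\dim(V/Z).$$
\end{lemma}

\begin{proof}
Let $\bb=\bigoplus_{k\geq1}\bb_k$ be the graded Lie algebra with $\bb_k=F_k(V)/F_{k-1}(V)$. Then $\beta$ is its bracket $\bb_1\times\bb_1\to\bb_2$. We carry out the cuts in all degrees at once. Start with $(\cc,\ii)=(\bb,0)$, and on cutting by $p\in\bb_1$ replace $(\cc,\ii)$ by
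$$\cc'=\{c\in\cc:[c,p]\in\ii\},\qquad\ii'=\ii+[\cc,p].$$
These are graded subspaces, and at the end $\cc_1=U$ and $\ii_2=W$. We claim that at every stage $\cc$ is a subalgebra, $[\cc,\ii]\subset\ii$, and
\begin{equation}\label{conserve}
\dim\ii_{k+1}+\dim\cc_k=\dim\bb_k.
\end{equation}
The last assertion persists because bracketing with $p$ induces an isomorphism $\cc_k/\cc'_k\to\ii'_{k+1}/\ii_{k+1}$. For the other two, take $c\in\cc'$ and $\tilde c\in\cc$, and write
$$[c,[\tilde c,p]]=[[c,\tilde c],p]+[\tilde c,[c,p]].$$
The last term lies in $\ii$. So the left side lies in $\ii'$, which shows that $[\cc',\ii']\subset\ii'$. If also $\tilde c\in\cc'$, then the left side lies in $\ii$, which shows that $[c,\tilde c]\in\cc'$. This proves the claim.

At the end, $Z\subset\cc$ and $[Z,Z]\subset\ii$ in $\bb$. Hence every bracket in $\bb$ of $k+1$ elements of $Z$ lies in $\ii_{k+1}$. It follows that
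$$\dim F_{k+1}(Z)\leq\dim F_k(V)+\dim\ii_{k+1}.$$
By \eqref{conserve}, $\dim\ii_2\leq\dim(V/Z)$, while $\dim\ii_{k+1}\leq\dim\bb_k\leq\epsilon_k(V)$ for $k\geq2$. The lemma follows.
\end{proof}

These two lemmas give a Freiman theorem for approximate Lie rings, which does not require nilpotence. Here $[X,X]$ denotes the set of brackets of two elements of $X$.

\begin{lemma}\label{liering}
Let $X$ be a finite nonempty subset of a Lie algebra with
$$|X+X|\leq K|X|,\qquad|X+[X,X]|\leq K|X|,$$
and let $V_0$ be a subspace with $\iota(X,V_0)\leq\log K$. Then for every $m\geq1$ and $\delta>0$ there is a subspace $V\subset V_0$ with
$$\dim V\leq C\log K,\qquad\epsilon_m(V)\leq\delta\log K,\qquad\iota(X,V)\leq C_{m,\delta}\log K.$$
\end{lemma}

\begin{proof}
Intersecting $V_0$ with the subspace from Lemma \ref{wpfr}(1), we get $V_1\subset V_0$ with $\dim V_1\leq C\log K$ and $\iota(X,V_1)\leq C\log K$. We construct a chain $V_1\supset V_2\supset\cdots$.

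Given $V_j$, put $L=2(\iota(X,V_j)+\log K)$. Choose $a\in X$ so that $B=(X-a)\cap V_j$ is as large as possible. Then $K|X|\leq e^{L/2}|B|$. So $|B+B|\leq e^L|B|$, and \eqref{cover} gives $\iota([X,X],V_j)\leq L/2$. For fixed $b',b''\in X$ and variable $b\in X$, the bracket
$$[b-a,b'-b'']=[b,b']-[b,b'']-[a,b'-b'']$$
therefore takes at most $e^L$ values modulo $V_j$. So Lemma \ref{bilinear} applies to $B$ and the bracket modulo $V_j$. Let $V_{j+1}$ be the subspace $Z$ which it provides. By \eqref{cover}, $\iota(X,V_{j+1})\leq CL$. By induction, $\iota(X,V_j)\leq C^j\log K$ for all $j$.

Since $\epsilon_1=0$, applying Lemma \ref{jacobi} $m-1$ times gives
$$\epsilon_m(V_{j+m-1})\leq2^m\dim(V_j/V_{j+m-1}).$$
The whole chain loses at most $C\log K$ dimensions. By the pigeonhole principle, there is a $j$, bounded in terms of $m$ and $\delta$, with $\dim(V_j/V_{j+m-1})\leq2^{-m}\delta\log K$. Take $V=V_{j+m-1}$.
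\end{proof}

Now let $N$ be a simply connected $s$-step nilpotent Lie group. By the Baker--Campbell--Hausdorff formula, $\exp\hh$ is a subgroup of $N$ for every rational subalgebra $\hh\subset\mathfrak n$. Write $\hh=\hh_1\supset\hh_2\supset\cdots$ for the lower central series, and when $\hh$ is finite-dimensional put
$$\Phi(\hh)=\sum_{k=1}^s\dim\hh_k.$$
The last lemma will remove the step from the dimension bound.

\begin{lemma}\label{descent}
Let $\hh$ be a finite-dimensional rational subalgebra of $\mathfrak n$, and let $A\subset\exp\hh$ be a $K$-approximate group. Then there is a subalgebra $\hh'\subset\hh$ such that $A$ is covered by $K^{C_s}$ cosets of $\exp\hh'$ and
$$\Phi(\hh')\leq\Phi(\hh)-\dim\hh+C\log K.$$
\end{lemma}

\begin{proof}
Put $H_k=\exp\hh_k$, and identify $H_k/H_{k+1}$ with $\hh_k/\hh_{k+1}$. The group commutator then induces the bracket of the graded Lie algebra $\mathfrak g=\bigoplus_k\hh_k/\hh_{k+1}$. Let $E_k(m)$ be the image of $A^m\cap H_k$ in $\hh_k/\hh_{k+1}$, and put
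$$X(m)=E_1(m)+\dots+E_s(m)\subset\mathfrak g,\qquad X=X(2).$$
Multiplying representatives in order shows that $|X(m)|\leq|A^{sm}|\leq K^{sm}|A|$. Also $[E_j(2),E_k(2)]\subset E_{j+k}(8)$, so both $X+X$ and $X+[X,X]$ lie in $X(8s)$.

Let $x,y$ be independent and uniform on $A$. Fix a representative in $A$ for each coset of $H_k$ which meets $A$. Write $x=a_kg_k$ and $y=b_kh_k$, where $a_k,b_k$ are the representatives of $xH_k,yH_k$. Let $P_k,Q_k$ be the images of $g_k,h_k$ in $\hh_k/\hh_{k+1}$, conditioned on the values of $a_k,b_k$. They are independent and take values in $E_k(2)$. Averaging over $a_k,b_k$, the chain rule gives
$$\sum_k\E\,\ent(P_k)=\sum_k\E\,\ent(Q_k)=\log|A|.$$
In particular $|X|\geq|A|$, and so
$$|X+X|\leq K^{8s^2}|X|,\qquad|X+[X,X]|\leq K^{8s^2}|X|.$$

The pair $(a_k,b_k)$ determines $x^{-1}y$ modulo $H_k$, and $x^{-1}y\equiv a_k^{-1}b_kg_k^{-1}h_k$ modulo $H_{k+1}$. So the chain rule also gives
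$$\log|A^2|\geq\ent(x^{-1}y)\geq\sum_k\E\,\ent(Q_k-P_k).$$
Thus the nonnegative quantities $\sum_kd[P_k;Q_k]$ and $\log|X|-\sum_k\ent(Q_k)$ have averages at most $\log K$ and $2s\log K$. By Markov's inequality we can fix the $a_k,b_k$ so that they are at most $3\log K$ and $6s\log K$.

Apply Lemma \ref{wpfr}(2) to each pair $P_k,Q_k$, obtaining $W_k\subset\hh_k/\hh_{k+1}$, and put $W=\bigoplus_kW_k$. Then $\dim W\leq C\log K$, with $C$ absolute. Some coset of $W_k$ contains at least $\exp(\ent(Q_k)-Cd[P_k;Q_k])$ points of $E_k(2)$. So some coset of $W$ contains at least $K^{-C_s}|X|$ points of $X$, and \eqref{cover} gives $\iota(X,W)\leq C_s\log K$.

Now apply Lemma \ref{liering} in $\mathfrak g$, with $K^{C_s}$ in place of $K$, and with $V_0=W$, $m=s$ and $\delta=1/C_s$. We get $V\subset W$ with $\iota(X,V)\leq C_s\log K$ and
$$\dim F_s(V)\leq\dim W+\log K\leq C\log K.$$
Let $Z$ be the intersection of $V$ with the degree one part $\hh/\hh_2$, and let $\hh'$ be the preimage of $Z$ in $\hh$. The image of $A$ in $\hh/\hh_2$ is a subset of $X$. Hence $A$ meets at most $K^{C_s}$ cosets of $\exp\hh'$.

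Finally, the image of $\hh'_k$ in $\hh_k/\hh_{k+1}$ is the degree $k$ part $Z^{(k)}$ of the subalgebra of $\mathfrak g$ generated by $Z$. Therefore
$$\dim\hh_k-\dim\hh'_k\geq\dim(\hh_k/\hh_{k+1})-\dim Z^{(k)}.$$
Summing over $k$ completes the proof, since $\sum_k\dim Z^{(k)}\leq\dim F_s(V)$.
\end{proof}

We can now prove the main theorem. We use a standard fact: if $H$ is a subgroup, then $A^2\cap H$ is a $K^3$-approximate group. Indeed, $A^4$ is covered by $K^3$ translates of $A$, and each of these meets any left coset of $H$ inside a translate of $A^2\cap H$. In particular, if $A$ meets $r$ left cosets of $H$, then it is covered by $r$ translates of $A^2\cap H$.

\begin{proof}[Proof of Theorem \ref{main}]
We start from the observation which underlies \cite{FKP}. There are a positive integer $q$ and a word $w$ of length $\ell$, depending only on $s$, such that for all $a_1,\dots,a_4\in N$,
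\begin{equation}\label{word}
q\big(\log a_1+\log a_2+[\log a_3,\log a_4]\big)=\log w(a_1,a_2,a_3,a_4).
\end{equation}
It suffices to check this for the generators of the free $s$-step nilpotent group of rank four. There it holds because every element of the rational Mal'cev completion has a positive power in the group.

Put $X=\log A$, so that $0\in X=-X$. By \eqref{word}, both $X+X$ and $X+[X,X]$ have size at most $|A^\ell|\leq K^\ell|X|$. Apply Lemma \ref{liering} with $K^\ell$ in place of $K$, and with $V_0=\mathfrak n$, $m=s$ and $\delta=1$. As $\mathfrak n$ has step $s$, the space $\hh=F_s(V)$ is a subalgebra. It satisfies
$$\dim\hh\leq C_s\log K,\qquad\iota(X,\hh)\leq C_s\log K.$$
Some coset $x_0+\hh$, with $x_0\in X$, contains at least $K^{-C_s}|A|$ points $x$ of $X$. By \eqref{word}, the elements $\exp(q(x-x_0))$ form a subset $B$ of $A^\ell\cap\exp\hh$. So $A$ meets at most $|AB|/|B|\leq K^{C_s}$ left cosets of $\exp\hh$.

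It remains to lower the dimension. Apply Lemma \ref{descent} to the $K^3$-approximate group $A^2\cap\exp\hh$, and replace $\hh$ by $\hh'$. This multiplies the number of cosets meeting $A$ by at most $K^{C_s}$. It lowers $\Phi$ by at least $\dim\hh-C_0\log K$, where $C_0$ is absolute. Repeat this for as long as $\dim\hh>(C_0+1)\log K$. The constant $K^3$ is the same at every repetition, and each repetition lowers $\Phi$ by at least $\log K$. Initially $\Phi\leq sC_s\log K$, so the number of repetitions is bounded in terms of $s$. We end with $\dim\hh\leq(C_0+1)\log K$, and with $A$ covered by $K^{C_s}$ left cosets of $\exp\hh$. This is (2).

For (1), note that $X'=\log(A^2\cap\exp\hh)$ is a subset of $\hh$ of size at least $K^{-C_s}|A|$. By \eqref{word}, $|X'+X|\leq|A^{2\ell}|\leq K^{2\ell}|A|$. So \eqref{cover} gives $\iota(X,\hh)\leq C_s\log K$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
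For (1) we may assume that $A$ generates $G$. The torsion elements then form a finite normal subgroup $T$. By Mal'cev's theorem \cite[Chapter 2]{Raghunathan}, $G/T$ embeds in a simply connected nilpotent Lie group of step at most $s$. Apply Theorem \ref{main} to the image $\bar A$ of $A$, and let $\Gamma$ be generated by $\bar A^2\cap\exp\hh$. Then $\bar A$ is covered by $K^{C_s}$ left cosets of $\Gamma$. The Hirsch length of $\Gamma$ is the dimension of the rational span of $\log\Gamma$, which is at most $\dim\hh$. The preimage of $\Gamma$ in $G$ is the required subgroup.

For (2), a theorem of Breuillard, Green and Tao \cite[Theorem 2.5]{BGTlinear} implies that $A$ is covered by $K^{C_d}$ left cosets of a nilpotent subgroup $H$ of step at most $d$. So $A$ is covered by $K^{C_d}$ translates of the $K^3$-approximate group $A^2\cap H$, and we apply (1) to that set.
\end{proof}

\end{document}
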